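\documentclass[12pt,reqno]{amsart}

\title{Non-reduced moduli of torsion-free sheaves on plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsthm,amssymb,enumerate}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem{remark}[subsubsection]{Remark}

\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fock}{\mathscr F}
\newcommand{\red}{\mathrm{red}}
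\newcommand{\m}{\mathfrak m}

\begin{document}

\begin{abstract}
We prove that the moduli of torsion-free sheaves of large rank on an integral
curve with a planar singularity of large multiplicity is not reduced, and that
its reduction is not Cohen--Macaulay. The same holds for Quot schemes of points.
\end{abstract}

\maketitle

\section*{Introduction}

A theorem of Altman, Iarrobino and Kleiman \cite{AIK} underlies most of what is
known about sheaves on singular curves. If an integral projective curve has only
planar singularities, then its compactified Jacobian and its Hilbert schemes of
points are irreducible, reduced, local complete intersections (see also
\cite{BGS}). Without planarity even reducedness can fail, as Kass showed
\cite{Kas}. In 1982 Rego extended the irreducibility statement to torsion-free
sheaves of arbitrary rank \cite{Re}. This leaves the question of whether the
moduli spaces of higher rank are also reduced and Cohen--Macaulay. The answer is
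yes for nodal curves, by work of Seshadri, Strickland and Faltings
\cite{Se,St,Fa}. Recent work on more complicated singularities, such as
\cite{HJO}, deals with the reduced structure of Quot schemes, and to our knowledge
the question has remained undecided. In this article we show that both properties
fail.

We work over $\C$. The local model for all these moduli spaces is the scheme
\[
Z_n(f)=\{(X,Y)\in \End(\C^n)^{2}\mid XY=YX,\ f(X,Y)=0\},
\]
where $f$ is an equation of the curve. Without the last condition it is normal and
Cohen--Macaulay, by a theorem of Sempliner and Yang \cite{SY}. Our main result
(Theorem \ref{main}) concerns squarefree $f$ of multiplicity at least $2000$ and
large $n$. It says that $Z_n(f)$ is not reduced, and that $Z_n(f)_{\red}$ does not
even satisfy Serre's condition $(S_2)$.

The scheme $Z_n(f)$ is generically smooth of pure dimension $n^2$, so there is no
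excess component to exhibit. We detect the nilpotents by the degrees of
semi-invariants. Following \cite{Ba} and \cite[\S\S2--3]{Na}, we present the Quot
scheme by commuting matrices with a framing, and we write its semi-invariants as
determinants of words in the matrices. For $n\gg0$ these determinants are
parametrized, in any given range of degrees, by a fermionic Fock space. Combined
with strange duality \cite{Be,MO}, reducedness then forces an upper bound on the
degrees needed to generate the bundle of $\mathfrak{sl}_N$-coinvariants over the
deformations of $y^a=x^b$ (\S2). The first Chern class of that bundle is known,
and for $N=10$ it violates the bound (\S3). A flatness criterion carries the
result over to other singularities (\S4).

The fermionic approach to level-rank duality is due to Frenkel and to
Nakanishi and Tsuchiya \cite{Fr,NT}. Weights of divisor classes at
quasi-homogeneous singularities were used systematically in \cite{AFS}. Our
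argument is not effective in $n$, and it says nothing about a given small rank.
We have not optimized the constant $2000$.

\section{The moduli of torsion-free sheaves}

Let $f\in\C[x,y]$ be non-constant and squarefree. A point of $Z_n(f)$ is a
structure of $\C[x,y]/(f)$-module on $V=\C^n$, and $[Z_n(f)/GL(V)]$ is the stack
of sheaves of length $n$ on the curve $f=0$. For a vector space $U$, consider the
triples $(X,Y,\psi)\in Z_n(f)\times\Hom(U,V)$ such that $\psi(U)$ generates the
module $V$. They form a principal $GL(V)$-bundle over
$\Quot(U\otimes\mathcal O,n)$. Torsion-free sheaves enter through the following
standard fact.

\begin{lemma}\label{smooth}
Let $C$ be an integral projective curve. Let $\mathcal E\to M$ be a surjection
from a vector bundle to a sheaf supported at a planar point $p$, and let $F$ be
its kernel. At this point of the stack of surjections from vector bundles to
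sheaves of finite length, both forgetful morphisms
\[
[\mathcal E\to M]\mapsto M,\qquad [\mathcal E\to M]\mapsto F
\]
are smooth.
\end{lemma}

\begin{proof}
Let $R'\to R$ be a small extension of Artin local rings, and suppose that the
surjection has been deformed over $R$. The bundle $\mathcal E_R$ lifts to $R'$,
and its map to $M_R$ lifts to any given $M_{R'}$. This proves the first assertion.

Now let $F_{R'}$ be given. Trivialize $\mathcal E_R$ on a Gorenstein affine
neighbourhood of $p$. There $\Ext^1(F,\mathcal O)=0$, so the inclusion
$F_R\to\mathcal O_R^{\oplus r}$ lifts to $F_{R'}\to\mathcal O_{R'}^{\oplus r}$.
The lift is injective with $R'$-flat cokernel, and it is an isomorphism off $p$.
Gluing $\mathcal O_{R'}^{\oplus r}$ to $F_{R'}|_{C\smallsetminus p}$ gives
$\mathcal E_{R'}$.
\end{proof}

\begin{lemma}\label{cyclic}
\begin{enumerate}[\rm(i)]
\item The modules supported at $n$ distinct smooth points are dense in $Z_n(f)$.
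Hence $Z_n(f)$ is generically smooth of pure dimension $n^2$, and it is
irreducible if $f$ is.
\item The open subscheme of cyclic modules is reduced, and its complement has
codimension at least two. If $f$ varies in a family of non-constant squarefree
polynomials over a smooth base, these open subschemes form a flat family.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is a form of Rego's theorem \cite{Re}, which says that every torsion-free
sheaf on an integral projective curve in a smooth surface is a limit of vector
bundles. Indeed, it suffices to deform a module $M$ supported at one singular
point $p$, and by finite determinacy we may place this singularity on an integral
projective plane curve. By Rego's theorem and Lemma \ref{smooth}, $M$ deforms to a
module which near $p$ is the cokernel of a square matrix. Adding a small scalar to
this matrix moves the support into the smooth locus, where the assertion is clear.

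(ii) The cyclic locus is smoothly equivalent to the Hilbert scheme of the curve.
This is the zero scheme of a section of a rank $n$ bundle on the smooth
$2n$-dimensional variety $\Hilb^n(\mathbb A^2)$. By (i) it is generically smooth of
dimension $n$. So it is a reduced local complete intersection, and it varies
flatly with $f$.

To bound the complement, stratify by the type of the support. Each point $p$ of the
support contributes separately to the dimension of a stratum minus $n^2$. A moving
smooth point contributes $1-\dim\End M_p$. This is at most $0$, and at most $-3$
if $M_p$ is not cyclic. The variety of commuting nilpotent pairs of size $j$ is
irreducible of dimension $j^2-1$ \cite{Ba}. So a singular point contributes at most
$-1$, and at most $-2$ if $M_p$ is not cyclic.
\end{proof}

We call a closed point $z$ of a scheme $Z$ \emph{bad} if $\mathcal O_{Z,z}$ is not
reduced and, moreover, $\mathcal O_{Z_{\red},z}$ does not satisfy $(S_2)$. In
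particular neither ring is Cohen--Macaulay. Badness depends only on the completed
local ring and is unaffected by smooth morphisms, so it makes sense for algebraic
stacks.

\begin{theorem}\label{main}
There is an integer $n_0$ with the following properties.
\begin{enumerate}[\rm(i)]
\item If $f$ is squarefree and has multiplicity at least $2000$ at the origin,
then $X=Y=0$ is a bad point of $Z_n(f)$ for every $n\geqslant n_0$.
\end{enumerate}
Let $C$ be an integral projective curve with a planar singular point $p$ of
multiplicity at least $2000$, and let $r\geqslant n_0$.
\begin{enumerate}[\rm(i)]
\setcounter{enumi}{1}
\item $\Quot(\mathcal O_C^{\oplus r},n)$ has a bad point for every
$n\geqslant n_0$.
\item For every vector bundle $\mathcal E$ of rank $r$, the sheaf
$\mathcal E\otimes\m_p$ is a bad point of the stack of torsion-free sheaves on $C$.
\item If $C$ has geometric genus at least two, the moduli space of stable
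torsion-free sheaves of rank $r$ and any given degree has a bad point.
\end{enumerate}
\end{theorem}

The proof occupies the remaining three sections.

\begin{remark}
By Lemma \ref{cyclic}, the nilpotents in (i) are supported in codimension at least
two. Thus $Z_n(f)$ has embedded components.
\end{remark}

\section{Fock space description of the semi-invariants}

We first treat one quasi-homogeneous curve, together with its deformations of
lower weight.

\begin{definition}\label{family}
Let $a,b\geqslant3$ be coprime, and put $f_0=y^a-x^b$ and $g=(a-1)(b-1)/2$. Let
\[
P=\C[c_{ij}\mid i,j\geqslant0,\ ai+bj<ab],\qquad B=\Spec P,
\]
\[
\mathbf f=f_0+\sum c_{ij}x^iy^j,\qquad \mathcal A=P[x,y]/(\mathbf f).
\]
We grade these rings by $\deg x=a$, $\deg y=b$ and $\deg c_{ij}=ab-ai-bj$, and we
write $P_+$ for the ideal of $0\in B$. For $s\in B$, let $A_s=\C[x,y]/(f_s)$ be the
fibre of $\mathcal A$. Let $\mathcal Z_n\to B$ be the family with fibres
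$Z_n(f_s)$. It is an affine cone, the entries of $X$ and $Y$ having degrees $a$
and $b$.
\end{definition}

Each $\Spec A_s$ is the complement of one smooth point $\infty$ in an integral
curve $C_s\subset\mathbb P(a,b,1)$ of arithmetic genus $g$. Setting $x=t^a$ and
solving for $y=t^b+\cdots$ by Hensel's lemma gives an embedding
$\mathcal A\subset P((t^{-1}))$, which is homogeneous for $\deg t=1$. Thus $t^{-1}$
is a formal parameter at $\infty$. We put
\[
K=\C((t^{-1})),\qquad K_-=t^{-1}\C[[t^{-1}]].
\]
The semigroup $\Gamma$ generated by $a$ and $b$ has $g$ gaps, all less than $2g$.
Their sum is $\sigma=g(2ab-a-b-1)/6$ \cite{BS}. We set
\begin{equation}\label{w}
w=\sigma-\frac{g(g-1)}2=\frac{(a^2-1)(b^2-1)}{24}.
\end{equation}

Fix $N,k\geqslant2$. Let $L=\bigoplus_{D\geqslant0}L_D$ be the integrable vacuum
module of level $k$ for the central extension of $\mathfrak{sl}_N\otimes K$. It is
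graded so that the vacuum has degree $0$ and $\mathfrak{sl}_N\otimes t^m$ raises
degrees by $m$. The graded $P$-module of coinvariants is
\[
\mathbb V=(L\otimes P)\big/(\mathfrak{sl}_N\otimes\mathcal A)(L\otimes P).
\]
Its fibres are $\mathbb V_s=L/(\mathfrak{sl}_N\otimes A_s)L$.

\begin{theorem}\label{bound}
Suppose that, for every $n$, the scheme-theoretic fibre of
$(\mathcal Z_n)_{\red}\to B$ over $0$ is reduced. If $C_s$ is smooth, then
$\mathbb V_s$ is spanned by the images of the $L_D$ with $D\leqslant Nkw$.
\end{theorem}

We prove this in the rest of the section. For the formalism of \S\ref{fock} and
\S\ref{tau}, see \cite[Chap.~14]{Kac}, \cite{SW} and \cite{BL}.

\subsection{}\label{fock}
Let $E=\C^N$, $U=\C^k$, $H=E\otimes U\otimes K$ and $H_-=E\otimes U\otimes K_-$.
The Fock space of charge zero is
\[
\Fock=\varinjlim_e\ \textstyle\bigwedge^{Nke}(H/t^{-e}H_-).
\]
The transition maps are given by the wedge product with a basis of
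$E\otimes U\otimes t^{-e-1}$. So $\Fock$ has a basis of semi-infinite wedges of
monomials, and the vacuum $|0\rangle$ is the wedge of all monomials with negative
exponent. The degree of a wedge is the sum of the exponents added to $|0\rangle$
minus the sum of those removed. Each $\Fock_{\leqslant D}$ is finite-dimensional.

The affine algebras $\widehat{\mathfrak{sl}}(E)$ and $\widehat{\mathfrak{gl}}(U)$
act on $\Fock$ at levels $k$ and $N$, and the two actions commute. We use
level-rank duality in the following form \cite{Fr,Ha,NT}.
\begin{quote}
As a $\widehat{\mathfrak{gl}}(U)$-module, $\Fock$ is a direct sum of irreducible
highest weight modules. The isotypic component of the vacuum module $L'$ is
$L\otimes L'$, where $L$ is identified with the
$\widehat{\mathfrak{sl}}(E)$-submodule generated by $|0\rangle$.
\end{quote}
Let $\pi:\Fock\to L$ be the projection onto $L\otimes L'$, followed by the
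projection of $L'$ onto its vacuum line. It preserves degrees. Any
$\widehat{\mathfrak{gl}}(U)$-submodule $\mathcal N\subset\Fock$ is the sum of its
isotypic components, and it meets $L\otimes L'$ in the tensor product of a subspace
of $L$ with $L'$. Therefore
\begin{equation}\label{proj}
\pi(\mathcal N)\subset\mathcal N.
\end{equation}

\subsection{}\label{tau}
Let $s\in B$ and let $R$ be an Artin local $\C$-algebra. By a \emph{lattice} over
$R$ we mean a projective $A_s\otimes R$-submodule $W\subset U\otimes K\otimes R$
of rank $k$ such that
\begin{itemize}
\item $W$ spans $U\otimes K\otimes R$ over $K\otimes R$, and
\item modulo $\m_R$, the map $W\to U\otimes(K/K_-)$ has index zero.
\end{itemize}
If $R$ is not mentioned, it is $\C$. Gluing $W$ to $U\otimes K_-$ gives a vector
bundle of rank $k$ on $C_s$ with Euler characteristic zero, and every such bundle
arises in this way.

For large $e$, the quotient of $(H/t^{-e}H_-)\otimes R$ by $E\otimes W$ is
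$R$-free of rank $Nke$. Taking top exterior powers gives a functional
\[
\tau_W:\Fock\otimes R\to R,
\]
well defined up to a unit. The equivariance of the Pl\"ucker embedding gives
\begin{equation}\label{equiv}
\tau_{\exp(\xi)W}=(\text{unit})\cdot\tau_W\circ\exp(-\xi)
\qquad(\xi\in\mathfrak{gl}(U)\otimes K\otimes\m_R).
\end{equation}

\subsection{}\label{semi}
Let $e\geqslant3g$ be a multiple of $a$. Put $n=k(e-g)$, $V=\C^n$ and
\[
\mathcal Q=\mathcal Z_n\times\Hom(U,V),
\]
where the coordinates on the second factor have degree zero. A point $(X,Y,\psi)$
defines a map $U\otimes\mathcal A\to V$ by $u\otimes h\mapsto h(X,Y)\psi(u)$.
Tensoring with $E$ and taking the $Nn$-th exterior power, we obtain a graded
$P$-linear map
\[
\textstyle\bigwedge^{Nn}_P(E\otimes U\otimes\mathcal A)\to\mathcal O(\mathcal Q),
\qquad\omega\mapsto\langle\omega\rangle.
\]

\emph{Every $GL(V)$-semi-invariant of weight $\det^N$ on $\mathcal Q$ or on
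$\mathcal Q_{\red}$ has the form $\langle\omega\rangle$.} Indeed, by reductivity
it lifts to the ambient affine space. By the first fundamental theorem
\cite[\S9]{PV}, it is a $P$-linear combination of products of traces
$\tr h(X,Y)$ and of $N$ determinants
\[
\det\bigl(h_1(X,Y)\psi(u_1)\mid\cdots\mid h_n(X,Y)\psi(u_n)\bigr).
\]
The traces are absorbed by the identity
\[
\tr(h)\det(v_1|\cdots|v_n)=\sum_i\det(v_1|\cdots|hv_i|\cdots|v_n).
\]
A product of $N$ determinants is $\langle\omega\rangle$ for a decomposable
$\omega$, obtained by using one basis vector of $E$ for each determinant.

The module $P[t]=P((t^{-1}))/t^{-1}P[[t^{-1}]]$ has a homogeneous basis with one
element in each degree $m\geqslant0$. It consists of the monomials $x^iy^j$ with
$j<a$, which form a basis of $\mathcal A$, and of the $t^m$ for the gaps $m$. Let
$\omega_{\mathrm{gap}}$ be the wedge of the $Nkg$ basis vectors of
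$E\otimes U\otimes P[t]$ that belong to gaps. Multiplying each factor of
$\omega\wedge\omega_{\mathrm{gap}}$ by $t^{-e}$ defines a $P$-linear injection
\[
\iota_e:\textstyle\bigwedge^{Nn}_P(E\otimes U\otimes\mathcal A)\to\Fock\otimes P,
\]
which shifts degrees by a constant. A basis wedge outside the image omits a factor
of degree less than $2g-e$ and contains a factor of non-negative degree. So the
image of $\iota_e$ contains all elements of degree at most $e-2g$. On this image we
define
\[
\Theta_e(\varphi)=\langle\iota_e^{-1}\varphi\rangle.
\]

Let $q$ be an $R$-point of $\mathcal Q$ over $s$, and assume that
$U\otimes A_s\otimes R\to V\otimes R$ is surjective with projective kernel $J$.
There is an exact sequence
\[
0\to V\otimes R\to\frac{U\otimes K\otimes R}{J+U\otimes K_-\otimes R}
\to U\otimes\frac{K}{A_s+K_-}\otimes R\to0,
\]
and the gap monomials give a basis of its last term. Since $A_s\cap K_-=0$, it
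follows that $t^{-e}J$ is a lattice and that
\begin{equation}\label{eval}
\Theta_e(\varphi)(q)=(\text{unit})\cdot\tau_{t^{-e}J}(\varphi(s)).
\end{equation}
Conversely, every lattice over $\C$ contained in $t^{-e}U\otimes A_s$ arises from
such a point $q$.

\subsection{}
We begin with the fibre $\mathcal Q_0$ of $\mathcal Q$ over $0\in B$.

\begin{claim}\label{central}
Let $v\in L_D$ with $Nkw<D\leqslant e-2g$. Then $\Theta_e(v)$ vanishes at every
closed point of $\mathcal Q_0$.
\end{claim}

\begin{proof}
Since $e-g\in\Gamma$, the module $J_0=t^{e-g}U\otimes A_0$ is a free submodule of
$U\otimes A_0$ of colength $n$. Choose a corresponding point $q_0$. The lattice
$W_0=t^{-g}U\otimes A_0$ is spanned by monomials. Hence $\tau_{W_0}$ is non-zero on
just one monomial wedge, namely the one whose exponents $m$ satisfy
$m+g\notin\Gamma$. The degree of this wedge is
\[
Nk\Bigl(\sigma-g^2+\frac{g(g+1)}2\Bigr)=Nkw.
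\]

Let $q$ be an $R$-point of $\mathcal Q_0$ that deforms $q_0$. Its kernel $J$ is a
flat deformation of a free module, so it is free. Thus
$t^{-e}J=\exp(\xi)(W_0\otimes R)$ for some
$\xi\in\mathfrak{gl}(U)\otimes K\otimes\m_R$. The vector $v$ is killed by
$\mathfrak{gl}(U)\otimes\C[[t^{-1}]]$, because $|0\rangle$ is and the two actions
commute. By the Poincar\'e--Birkhoff--Witt theorem, every component of
$\exp(-\xi)v$ has degree at least $D>Nkw$. Now \eqref{equiv} and \eqref{eval} give
$\Theta_e(v)(q)=0$.

So $\Theta_e(v)$ vanishes in a neighbourhood of $q_0$ in $\mathcal Q_0$. The claim
follows, since $\mathcal Q_0$ is irreducible by Lemma \ref{cyclic}.
\end{proof}

\subsection{}
Next fix $s$ such that $C_s$ is smooth. Let $\mathcal N_e\subset\Fock$ be the common
kernel of the $\tau_W$ for the lattices $W\subset t^{-e}U\otimes A_s$. Since
$t^{-e}=x^{-e/a}$, these subspaces decrease as $e$ runs through the multiples of
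$a$. Put $\mathcal N=\bigcap_e\mathcal N_e$.

\begin{claim}\label{submodule}
$\mathcal N$ is a $\widehat{\mathfrak{gl}}(U)$-submodule, and it is killed by
$\tau_W$ for every lattice $W$.
\end{claim}

\begin{proof}
Let $u\in\mathcal N$ and $\xi\in\mathfrak{gl}(U)\otimes K$, and let $W$ be any
lattice. We must show that $\tau_W(u)=\tau_W(\xi u)=0$.

The ring $A_s[1/x]$ contains elements of every order, so it is dense in $K$. Since
$W$ is projective, $\Hom_{A_s}(W,U\otimes A_s[1/x])$ is dense in
\[
\Hom_{A_s}(W,U\otimes K)=\mathfrak{gl}(U)\otimes K.
\]
Choose $\alpha$ and $\beta$ in this dense subspace, close to $1$ and $\xi$
respectively. Over the dual numbers $R=\C[\epsilon]$, put
\[
W'=(\alpha+\epsilon\beta)(W\otimes R)=\gamma(1+\epsilon\xi)(W\otimes R),
\qquad\gamma=(\alpha+\epsilon\beta)(1-\epsilon\xi).
\]
We may arrange that $\gamma\equiv1$ modulo so high a power of $t^{-1}$ that
$\gamma$ preserves $H_-\otimes R$ and fixes $u$. Then $W'$ is a lattice over $R$,
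and \eqref{equiv} gives
\[
\tau_{W'}(u)=(\text{unit})\cdot\bigl(\tau_W(u)-\epsilon\,\tau_W(\xi u)\bigr).
\]

For large $e$ we have $t^eW'\subset U\otimes A_s\otimes R$. This inclusion stays
injective modulo $\epsilon$, so it defines an $R$-point of the Quot scheme of the
smooth curve $\Spec A_s$. That Quot scheme is smooth. By \eqref{eval} and the
assumption $u\in\mathcal N_e$, the semi-invariant $\Theta_e(u)$ vanishes at all its
closed points. It therefore vanishes at our $R$-point, which means that
$\tau_{W'}(u)=0$.
\end{proof}

\begin{claim}\label{SD}
$L\cap\mathcal N$ maps to zero in $\mathbb V_s$.
\end{claim}

\begin{proof}
By \cite{BL}, the dual of $\mathbb V_s$ is the space of theta functions of level
$k$ on the moduli of $SL_N$-bundles on $C_s$. The identification is as follows.
Let $\mathcal E_\gamma$ be the bundle obtained by regluing the trivial bundle at
$\infty$ by $\gamma\in SL_N(K)$, and let $\hat\gamma$ be a lift of $\gamma$ to the
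central extension. A functional $\ell$ corresponds to the section whose value at
$\mathcal E_\gamma$ is $\ell(\hat\gamma|0\rangle)$.

Let $W$ be a lattice, with associated bundle $\mathcal G$. The perfect Lie algebra
$\mathfrak{sl}(E)\otimes A_s$ preserves $E\otimes W$, so $\tau_W|_L$ factors through
$\mathbb V_s$. Its value on $\hat\gamma|0\rangle$ is the determinant of
\[
(E\otimes W)\oplus\gamma H_-\to H,
\]
and this complex computes the cohomology of $\mathcal E_\gamma\otimes\mathcal G$.
Hence $\tau_W|_L$ is, up to a non-zero scalar, the determinantal theta function
attached to $\mathcal G$.

The strange duality theorem (\cite[Theorem 2]{MO}; see \cite{Be} for general
curves) states that these functions span all theta functions of level $k$, as
$\mathcal G$ runs through the bundles of rank $k$ with $\chi(\mathcal G)=0$. So the
$\tau_W|_L$ span the dual of $\mathbb V_s$. They all vanish on $L\cap\mathcal N$ by
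Claim \ref{submodule}.
\end{proof}

\subsection{}
We can now prove Theorem \ref{bound}. Let $v\in L_D$ with $D>Nkw$. Choose
$e\geqslant D+2g$ so large that $\mathcal N_e$ and $\mathcal N$ have the same
intersection with the finite-dimensional space $\Fock_{\leqslant D}$.

By assumption, the fibre of
$\mathcal Q_{\red}=(\mathcal Z_n)_{\red}\times\Hom(U,V)$ over $0$ is reduced. So
Claim \ref{central} gives $\Theta_e(v)\in P_+\mathcal O(\mathcal Q_{\red})$. Take the
homogeneous component of weight $\det^N$ in such an expression, and apply
\S\ref{semi}. We find $\varphi\in\Fock\otimes P_+$, homogeneous of degree $D$, such
that $\Theta_e(v-\varphi)=0$ on $\mathcal Q_{\red}$.

Now evaluate at $s$. We have $\varphi(s)\in\Fock_{\leqslant D-1}$, and \eqref{eval}
shows that $v-\varphi(s)$ lies in $\mathcal N_e$, hence in $\mathcal N$. By Claim
\ref{submodule} and \eqref{proj},
\[
v-\pi(\varphi(s))\in L\cap\mathcal N.
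\]
By Claim \ref{SD}, $v$ has the same image in $\mathbb V_s$ as an element of
$L_{\leqslant D-1}$. Induction on $D$ finishes the proof. \qed

\section{Calculation of the determinant of $\mathbb V$}

In this section we show that the conclusion of Theorem \ref{bound} is false for
suitable $a,b,N,k$.

\subsection{}
Let $\mu,\nu$ run through the dominant weights of $\mathfrak{sl}_N$ of level at most
$k$. We regard weights as vectors in $\mathbb R^N$ with sum zero. Let $\rho$ be the
half-sum of the positive roots, so that $|\rho|^2=N(N^2-1)/12$, and put
\[
\kappa=k+N,\qquad c=\frac{k(N^2-1)}{\kappa},\qquad
h_\mu=\frac{|\mu+\rho|^2-|\rho|^2}{2\kappa}.
\]
The coinvariants of $L$ form a vector bundle on $\overline{\mathcal M}_{g,1}$
\cite{TUY}. Let $r_g$ be its rank. Let $r_{g-1}(\mu)$ be the dimension of the space
of coinvariants in genus $g-1$ with insertions $\mu$ and $\mu^*$. Modulo the
boundary divisors of reducible curves, the first Chern class of this bundle is
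\begin{equation}\label{chern}
r_g\Bigl(\frac c2\,\lambda-\bar h\,\delta_{\mathrm{irr}}\Bigr),
\qquad \bar h=\sum_\mu h_\mu\frac{r_{g-1}(\mu)}{r_g}.
\end{equation}
Here $\lambda$ is the Hodge class. This formula is due to Marian, Oprea and
Pandharipande \cite[Theorem 3]{MOP}. We state it for coinvariants, with the sign
conventions of \cite{DGT}.

\subsection{}
Let $B^\circ\subset B$ be the locus where $C_s$ has at worst nodes. The $2$-jet of
$f_s$ at a given point of the plane is arbitrary, so a worse singularity at that
point imposes four conditions. Hence $B\smallsetminus B^\circ$ has codimension at
least two. The sections of a $\mathbb G_m$-linearized line bundle on $B^\circ$
therefore form a graded free $P$-module of rank one. We write $\wt$ for the degree
of its generator. It is additive under tensor product.

The pointed curves $(C_s,\infty)$ define a morphism
$[B^\circ/\mathbb G_m]\to\overline{\mathcal M}_{g,1}$ whose image contains no
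reducible curve. The bundle of coinvariants pulls back to $\mathbb V|_{B^\circ}$.
Its linearization is our grading, because a rescaling of the parameter $t$ acts on
$L$ through the degree operator. The two classes in \eqref{chern} have the
following weights.

The dual of the Hodge bundle is the cokernel of $\mathcal A\to P[t]$, which has the
gap monomials as a basis. So $\wt\lambda=-\sigma$.

The algebra $P[x,y]/(\mathbf f_x,\mathbf f_y)$ is graded and free over $P$ of rank
$2g$. The determinant $\Delta$ of multiplication by $\mathbf f$ on it is
homogeneous of degree
\[
d=2g\,ab.
\]
Near a point of $B^\circ$, the function $\Delta$ is a unit times the product of the
critical values of $\mathbf f$ at the nodes. By the Morse lemma, these critical
values are smoothing parameters for the nodes. Thus $\delta_{\mathrm{irr}}$ pulls
back to the divisor of $\Delta$. The corresponding line bundle is generated by
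$1/\Delta$, so $\wt\delta_{\mathrm{irr}}=-d$. We conclude that
\begin{equation}\label{weight}
\wt\det\mathbb V=r_g\Bigl(d\,\bar h-\frac c2\,\sigma\Bigr).
\end{equation}

Suppose that $\mathbb V_s$ is spanned by $L_{\leqslant Nkw}$ for some
$s\in B^\circ$. Choose $r_g$ homogeneous elements of $L_{\leqslant Nkw}$ that map to
a basis of $\mathbb V_s$. Their wedge is a non-zero homogeneous section of
$\det\mathbb V$ of degree at most $r_gNkw$. So the conclusion of Theorem
\ref{bound} implies
\begin{equation}\label{ineq}
d\,\bar h-\frac c2\,\sigma\leqslant Nkw.
\end{equation}

\subsection{}
It remains to estimate $\bar h$ from below.

\begin{claim}\label{mean}
If $N=10$ and $k=10^5$, then $\bar h>k\bigl(\frac5{12}+\frac1{800}\bigr)$ for
every $g$.
\end{claim}

\begin{proof}
Put $\theta_\mu=(\mu+\rho)/\kappa$. For $\xi\in\Z^N$, taken modulo $(1,\dots,1)$,
put
\[
\alpha_\xi(\theta)=\sum_{u\in\mathfrak S_N}\sgn(u)\,
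e^{2\pi i\langle u\xi,\theta\rangle}.
\]
The modular $S$-matrix is unitary, and $S_{\mu\nu}$ is a constant times
$\overline{\alpha_{\nu+\rho}(\theta_\mu)}$ \cite[Chap.~13]{Kac}. The Verlinde
formula reads
\[
r_g=\sum_\nu S_{0\nu}^{2-2g},\qquad
r_{g-1}(\mu)=\sum_\nu|S_{\mu\nu}|^2S_{0\nu}^{2-2g},
\]
with $S_{0\nu}>0$. So $\bar h$ is a weighted average of the numbers
$\sum_\mu|S_{\mu\nu}|^2h_\mu$, and it suffices to bound each of them. Fix $\nu$, and
write $\mathbf E$ for the mean over $\theta=\theta_\mu$ with respect to the
probabilities $|S_{\mu\nu}|^2$.

The points $\theta_\mu$ lie in the alcove $\theta_1>\dots>\theta_N>\theta_1-1$. They
are permuted by the map
\[
\theta\mapsto(\theta_N+1,\theta_1,\dots,\theta_{N-1})-\tfrac1N(1,\dots,1).
\]
This map preserves $|\alpha_{\nu+\rho}|$, and it permutes the coordinates of
$\eta=\theta-\rho/N$ cyclically. Hence $\mathbf E\,\eta=0$, and
\begin{equation}\label{split}
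\mathbf E|\theta|^2=\frac{N^2-1}{12N}+\mathbf E|\eta|^2.
\end{equation}

Let $p_m=\sum_je^{2\pi im\theta_j}$. We use the Fourier series
\[
z^2-z=-\frac16+\frac1{\pi^2}\sum_{m\geqslant1}\frac{\cos2\pi mz}{m^2}
\qquad(0\leqslant z\leqslant1)
\]
to obtain
\begin{equation}\label{fourier}
\begin{aligned}
N|\eta|^2&=\sum_{i<j}\bigl((\theta_i-\theta_j)^2-(\theta_i-\theta_j)\bigr)
+\frac{N^2-1}{12}\\
&=\frac1{2\pi^2}\sum_{m\geqslant1}\frac{|p_m|^2}{m^2}-\frac1{12}.
\end{aligned}
\end{equation}

Represent $\nu+\rho$ by $\xi\in\Z^N$. Its entries have $N$ distinct residues modulo
$\kappa$; call this set of residues $I$. If $\varepsilon_j$ denotes the $j$-th unit
vector, then
\[
p_m\alpha_\xi=\sum_j\alpha_{\xi+m\varepsilon_j}.
\]
As a function on the set $\{\theta_\mu\}$, $\alpha_{\xi'}$ is alternating in $\xi'$
under the affine Weyl group, which is generated by $\mathfrak S_N$ and the
translations by $\kappa$ times the roots. So it vanishes if two entries of $\xi'$
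are congruent modulo $\kappa$. Otherwise it equals $\pm\alpha_{\nu'+\rho}$ for a
unique $\nu'$. Two vectors $\xi'$ with the same sum of entries can give the same
$\nu'$ only if they have the same set of residues. For $0<m<\kappa$ the non-zero
terms of the sum above have different sets of residues. The unitarity of $S$
therefore gives
\[
\mathbf E|p_m|^2=\#\{i\in I\mid i+m\notin I\}\qquad(0<m<\kappa).
\]

Two cyclically consecutive elements of $I$ are at distance at least
$\kappa/N>1000$. Number the elements of $I$ downwards, starting just below this gap.
If $i$ is the $j$-th element, then at most $j-1$ of the residues
$i+1,\dots,i+1000$ lie in $I$. Hence
\[
\sum_{m\geqslant1}\frac{\mathbf E|p_m|^2}{m^2}
\geqslant\sum_{j=1}^{10}\sum_{m=j}^{1000}\frac1{m^2}
\geqslant\sum_{m=1}^{10}\frac1m+10\Bigl(\frac1{11}-\frac1{1001}\Bigr)>3.8.
\]
Combining this with \eqref{split}, \eqref{fourier} and $\pi^2<9.87$, we get
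\[
\mathbf E|\theta|^2>\frac N{12}+\frac1{2N}\Bigl(\frac{3.8}{\pi^2}-\frac13\Bigr)
>\frac N{12}+\frac1{400}.
\]
Finally, $|\rho|^2/2\kappa\leqslant N^2/24$, so
\[
\mathbf E\,h_\mu=\frac\kappa2\,\mathbf E|\theta|^2-\frac{|\rho|^2}{2\kappa}
>\frac{kN}{24}+\frac k{800}.\qedhere
\]
\end{proof}

\subsection{}
From now on let
\[
a=1000,\qquad b=1001,\qquad N=10,\qquad k=10^5.
\]
By \eqref{w},
\[
Nkw=\frac{5k}{12}\,d\,\frac{(a+1)(b+1)}{ab}=dk\Bigl(\frac5{12}+\frac1{1200}\Bigr).
\]
We have $c<99$, $\sigma<2g^2$ and $d>4g^2$, so $c\sigma/2<25d$. Claim \ref{mean}
now gives
\[
d\,\bar h-\frac c2\,\sigma-Nkw>d\Bigl(\frac k{2400}-25\Bigr)>0.
\]
This contradicts \eqref{ineq}. So the hypothesis of Theorem \ref{bound} fails for
some $n$. The non-reduced locus of an affine cone contains the vertex as soon as it
is non-empty, and we have proved the following.

\begin{theorem}\label{fibre}
For $(a,b)=(1000,1001)$ there is an integer $n_0$ such that the fibre of
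$(\mathcal Z_{n_0})_{\red}\to B$ over $0$ is not reduced at $X=Y=0$. \qed
\end{theorem}

\section{Passage to an arbitrary singularity}

We need a flatness criterion. It is a variant of Hironaka's lemma; compare
\cite{Ko}.

\begin{lemma}\label{flat}
Let $(f_s)_{s\in T}$ be a family of non-constant squarefree polynomials over a
smooth variety. Let $\mathcal Z\to T$ be the family with fibres $Z_s=Z_n(f_s)$, and
let $z\in Z_s$ be a closed point.
\begin{enumerate}[\rm(i)]
\item If $(Z_s)_{\red}$ satisfies $(S_2)$ at $z$, then $\mathcal Z_{\red}\to T$ is
flat at $z$, and its fibre over $s$ coincides with $(Z_s)_{\red}$ near $z$.
\item If $\dim T=1$ and $Z_s$ is reduced at $z$, then $\mathcal Z\to T$ is flat
at $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $O$ be the completed local ring of $\mathcal Z$ at $z$, and let $\m$ be the
maximal ideal of $\mathcal O_{T,s}$. Let $\Omega_j\subset\Spec O/\m^{j+1}O$ be the
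inverse image of the cyclic locus, and put $O_j=H^0(\Omega_j,\mathcal O)$. By Lemma
\ref{cyclic}\,(ii) and the condition $(S_2)$, we have $O_0=(O/\m O)_{\red}$. The
flatness of the cyclic locus gives exact sequences
\[
0\to(\m^j/\m^{j+1})\otimes O_0\to O_j\to O_{j-1}.
\]
The left term is the image of $\m^jO$. By induction, $O\to O_j$ is surjective and
$O_j/\m^jO_j=O_{j-1}$. As $O$ is complete, $O'=\varprojlim O_j$ is a quotient of
$O$, and
\[
\operatorname{gr}_\m O'=\operatorname{gr}_\m\mathcal O_{T,s}\otimes O_0.
\]
So $O'$ is reduced, and it is flat over $\mathcal O_{T,s}$ with fibre $O_0$.

It remains to see that the kernel of $O\to O'$ is nilpotent. By Krull's
intersection theorem, it vanishes in the localization of $O$ at any point of
$\Omega_0$. By Lemma \ref{cyclic}, $\mathcal Z$ has pure dimension $\dim T+n^2$, and
so does $O$. Every component of $\Spec O$ therefore meets the closed fibre in
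dimension at least $n^2$, and hence meets $\Omega_0$. So the kernel lies in every
minimal prime, and $O'=O_{\red}$.

(ii) Let $u$ be a uniformizer at $s$, and let $J\subset\mathcal O_{\mathcal Z,z}$ be
the ideal of $u$-power torsion. It vanishes on the cyclic locus, which is dense in
$Z_s$. As $Z_s$ is reduced at $z$, we get $J\subset(u)$. This gives $J=uJ$, and so
$J=0$.
\end{proof}

\subsection{}
We prove Theorem \ref{main}\,(i), with $n_0$ as in Theorem \ref{fibre}.

First consider $f_0=y^{1000}-x^{1001}$. The fibre of $(\mathcal Z_{n_0})_{\red}$
over $0$ is a closed subscheme of $Z_{n_0}(f_0)$ with the same support, and it is
not reduced at the origin. So $Z_{n_0}(f_0)$ is not reduced there. By Lemma
\ref{flat}\,(i), its reduction does not satisfy $(S_2)$ there. Thus the origin is a
bad point. For $n>n_0$, adding $n-n_0$ distinct smooth points to this module gives a
bad point of $Z_n(f_0)$. The bad locus is closed and $\mathbb G_m$-stable, so the
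origin is bad for every $n\geqslant n_0$.

Now let $f$ be squarefree of multiplicity at least $2000$. By Bertini's theorem,
$f+sf_0$ is squarefree for all $s$ in an open neighbourhood $T$ of $0$ in
$\mathbb A^1$. The Jacobian ideal of $f_0$ is $(x^a,y^{a-1})$, and
\[
(x,y)^{2a-2}\subset(x,y)^2\,(x^a,y^{a-1}).
\]
By the finite determinacy theorem, the germ $f+sf_0=0$ is isomorphic to $f_0=0$ for
$s\neq0$. The completed local ring of $Z_n$ at the origin depends only on this germ.
So the origin is a bad point of $Z_n(f+sf_0)$ for $s\neq0$ and $n\geqslant n_0$.

For a flat morphism of finite type in characteristic zero, the set of points where
the fibre is reduced is open, and so is the set where it satisfies $(S_2)$
\cite[\S12.1]{EGA}. If $Z_n(f)$ were reduced at the origin, Lemma \ref{flat}\,(ii)
would therefore show that $Z_n(f+sf_0)$ is reduced at the origin for general $s$. If
$Z_n(f)_{\red}$ satisfied $(S_2)$ at the origin, Lemma \ref{flat}\,(i) would show
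that the general fibre of $\mathcal Z_{\red}\to T$ is reduced and $(S_2)$ at the
origin. Near that point this fibre would be $Z_n(f+sf_0)_{\red}$. Both conclusions
are false, so (i) follows.

\subsection{}
Assertion (ii) follows from (i) by taking a quotient
$\mathcal O_C^{\oplus r}\to\mathcal O_p^{\oplus n_0}\oplus M'$, where $\mathcal O_p$
is the skyscraper sheaf of length one and $M'$ is the structure sheaf of $n-n_0$
distinct smooth points. Assertion (iii) follows from (i) with $n=r$, by applying
Lemma \ref{smooth} to $\mathcal E\to\mathcal E\otimes\mathcal O_p$.

For (iv), let $\widetilde C$ be the normalization of $C$. It carries stable bundles
of every rank and degree, and every bundle on $\widetilde C$ is pulled back from
$C$. Over the stable locus, the stack of sheaves is a $\mathbb G_m$-gerbe over the
moduli space. So (iv) follows from (iii) and the next claim.

\begin{claim}
If the pull-back of $\mathcal E$ to $\widetilde C$ is stable, then
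$F=\mathcal E\otimes\m_p$ is stable.
\end{claim}

\begin{proof}
Put $I=\m_p$ and $\widetilde I=I\cdot\mathcal O_{\widetilde C}$, and let $\ell$ be
the length of $\widetilde I/I$. Then $\widetilde F=\mathcal E\otimes\widetilde I$ is
a stable bundle on $\widetilde C$, and $\chi(F)=\chi(\widetilde F)-r\ell$.

Let $G\subset F$ have rank $j$ with $0<j<r$, and let
$\widetilde G\subset\widetilde F$ be the subbundle that agrees with $G$ generically.
At each singular point $q$ of $C$, a general projection
$\mathcal E_q\to\mathcal O_{C,q}^{\oplus j}$ maps $\widetilde G_q$ isomorphically
onto $\widetilde I_q^{\oplus j}$, and it maps $G_q$ into $I_q^{\oplus j}$. So
$\widetilde G/G$ has length at least $j\ell$. Therefore
\[
\frac{\chi(G)}j\leqslant\frac{\chi(\widetilde G)}j-\ell
<\frac{\chi(\widetilde F)}r-\ell=\frac{\chi(F)}r.\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{main}.

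\end{document}
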